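\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\val}{val}
\newcommand{\St}{\mathrm{St}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}

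\title[On the non-vanishing of $B(k,\LL)$]{On the non-vanishing of Breuil's representations $B(k,\LL)$ over arbitrary $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Breuil attached to a weight $k>2$ and an $\LL$-invariant a unitary Banach representation $B(k,\LL)$ of $\GL_2(\QQ_p)$ and conjectured that it is non-zero. Colmez proved this with $(\varphi,\Gamma)$-modules. The definition makes sense over any finite extension $F$ of $\QQ_p$, where non-vanishing has been known for $\LL$-invariants of automorphic origin. We prove it for all $F$, $k$, and $\LL$. More precisely, we embed the underlying locally analytic representation in an admissible unitary one, and we allow arbitrary algebraic weights at the other embeddings of $F$.
\end{abstract}

\maketitle

\section{Introduction}\label{secInt}

Let $p$ be any prime, let $F\subset\overline{\QQ}_p$ be a finite extension of $\QQ_p$, and let $G=\GL_2(F)$. All representations have coefficients in a sufficiently large finite extension $E\subset\overline{\QQ}_p$ of $F$. This article is about a family of locally $F$-analytic representations $\Sigma(k,\LL)$ of $G$, indexed by an integer $k\geqslant2$ and an element $\LL\in E$. We recall their construction in section~\ref{secRep}. Each of them has three constituents,
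\[\St\otimes\underline{\Sym}^{k-2},\qquad\text{a locally analytic principal series},\qquad\underline{\Sym}^{k-2},\]
where $\St$ is the smooth Steinberg representation, and $\LL$ specifies how the last constituent is attached to the other two. We write $B(k,\LL)$ for the universal unitary completion of $\Sigma(k,\LL)$, in the sense of~\cite{Eme05}.

\textbf{The conjecture.} For $F=\QQ_p$ these representations were introduced by Breuil in~\cite{Bre04} and~\cite{Bre10}, as the counterparts of the two-dimensional semi-stable non-crystalline Galois representations. The first difficulty is that a universal completion can be zero, and Breuil conjectured that this does not happen. For general $F$, a non-critical semi-stable representation has a weight and an $\LL$-invariant at each embedding of $F$. Schraen constructed in~\cite{Sch10} a locally $\QQ_p$-analytic representation of $G$ from these data, and it is expected to occur in the unitary representation predicted by the $p$-adic Langlands programme (see~\cite{Din16}). If all weights but one are equal to $2$, then it contains a twist of $\Sigma(k,\LL)$. This leads to the following direct extension of Breuil's conjecture.

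\begin{conjecture}\label{conj}
For every $F$, every $k>2$, and every $\LL$, we have $B(k,\LL)\neq0$.
\end{conjecture}

\textbf{Known results.} For $F=\QQ_p$, Breuil proved the conjecture in~\cite{Bre04} for the $\LL$-invariants of certain modular forms, and Breuil and M\'ezard treated a range of small weights in~\cite{BM10}. Colmez settled the case $F=\QQ_p$ in~\cite{Col10}, and the reductions of these representations for $p\geqslant5$ and $k\leqslant p+1$ are computed in~\cite{CG23}. For general $F$, invariant norms on the first constituent, which does not see $\LL$, are provided by the work of Teitelbaum, Vign\'eras, and Sorensen in~\cite{Tei93}, \cite{Vig08}, and~\cite{Sor13}. Ding found Schraen's representation in the completed cohomology of Shimura curves in~\cite{Din16}, for parameters that come from Hilbert eigenforms. In~\cite{Din19} he proved a similar result for points in the support of the patched module of~\cite{CEG16}. We know of no earlier result that covers all $k$ and $\LL$ for any field $F\neq\QQ_p$.

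\textbf{The main theorem.} For each embedding $\tau:F\to E$ other than the inclusion, let $k_\tau\geqslant2$ be an integer, and let
\[\textstyle H=\bigotimes_{\tau\neq\mathrm{id}}\underline{\Sym}_\tau^{k_\tau-2}.\]
Up to normalization, $\Sigma(k,\LL)\otimes H$ is the part of Schraen's representation that records the $\LL$-invariant at one embedding.

\begin{theorem}\label{main}
Suppose that the integers $k$ and $k_\tau$ are not all equal to $2$. For every $\LL\in E$ there is a continuous $G$-equivariant injection of $\Sigma(k,\LL)\otimes H$ into an admissible unitary Banach representation of $G$. In particular, conjecture~\ref{conj} is true.
\end{theorem}

The proof is local and uses no Galois representations. We restrict to a cocompact free subgroup $\Gamma$ of $G$ and show that the completion is presented by a \emph{square} matrix over the $p$-adically completed group algebra of $\Gamma$. We then prove that the cokernel of such a matrix has many finite-dimensional quotients (proposition~\ref{mainprop}), and we induce one of them back to $G$. Section~\ref{secSch} explains the reduction to $\Gamma$, and section~\ref{secProof} assembles the argument. The theorem prescribes one $\LL$-invariant. We do not prove that the $\LL$-invariants at several embeddings can be prescribed at once.

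\section{The representations $\Sigma(k,\LL)$}\label{secRep}

Let $\OO$ be the ring of integers of $F$, let $\varpi$ be a uniformizer, let $q=\#\OO/\varpi$, and let $\val(\varpi)=1$. We assume that $E$ contains $\tau(F)$ and a chosen square root of $\tau(\varpi)$ for every $\tau:F\to\overline{\QQ}_p$. Let $\underline{\Sym}^j_\tau$ be the space of homogeneous polynomials of degree $j$ in $\xi=(x,y)$, with the action
\[(gP)(\xi)=\tau(\varpi)^{-j\val(\det g)/2}P(\xi\,\tau(g)).\]
We drop the index $\tau$ for the inclusion, and we put
\[\textstyle h=k-2,\qquad h'=\sum_{\tau\neq\mathrm{id}}(k_\tau-2),\qquad V=\underline{\Sym}^h,\qquad\VV=V\otimes H.\]
Thus $h+h'>0$. The representation $\VV$ is irreducible, and every $g\in G$ acts on it with unit determinant.

Let $\lambda=\log_\LL:F^\times\to E$ be the branch of the logarithm with $\lambda(p)=\LL$. Let $\mathcal C$ be the space of locally $F$-analytic functions $f:F^2\setminus\{0\}\to E$ for which there is a (necessarily unique) $P_f\in V$ with
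\[f(t\xi)=t^h\bigl(f(\xi)+\lambda(t)P_f(\xi)\bigr)\qquad\text{for all }t\in F^\times.\]
It has its usual inductive limit topology, and $G$ acts on it by
\[(gf)(\xi)=\varpi^{-h\val(\det g)/2}\bigl(f(\xi g)-\tfrac12\lambda(\det g)P_f(\xi g)\bigr).\]
The scalar matrix $\varpi$ acts trivially. We abbreviate $f(z,1)$ to $f(z)$. Define
\[\ell_\lambda(x,y)=\lambda(y)\text{ if }|x|\leqslant|y|,\qquad\ell_\lambda(x,y)=\lambda(x)\text{ if }|x|>|y|.\]
Then $P\mapsto P\ell_\lambda$ is a linear section of the equivariant map $f\mapsto P_f$. The space $\mathcal C$ also contains $V$ as a subrepresentation, and we set
\[\Sigma(k,\LL)=\mathcal C/V,\qquad\Sigma=\Sigma(k,\LL)\otimes H.\]
Let $\Sigma^1\subset\Sigma$ be the subspace where $P_f=0$. Let $\Sigma^0\subset\Sigma^1$ be the subspace given by the functions that are locally in $V$. Then
\[\Sigma^0=\St\otimes\VV,\qquad\Sigma/\Sigma^1=\VV,\]
where $\St$ is the space of locally constant functions on $\PP^1(F)$ modulo constants. The representation $\Sigma^0$ is irreducible, by Prasad's appendix to~\cite{ST01}.

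We regard $G$ as a Lie group over $\QQ_p$. Over $E$ its Lie algebra is a product of copies of $\mathfrak{gl}_2$ indexed by the embeddings. The factors with $\tau\neq\mathrm{id}$ act only on $H$, and they generate $\End(H)$. This reduces the next two lemmas to the case of trivial $H$, which we assume in their proofs. Both are part of the known structure of $\Sigma$ (compare~\cite{Bre04} and~\cite{Sch10}). Note that the element $\mat0010$ of the Lie algebra acts on $f(z)$ as $d/dz$.

\begin{lemma}\label{lalg}
Let $\psi:\VV\to\Sigma$ be a linear map that commutes with an open subgroup of $G$. Then there is some $\phi\in\St$ such that $\psi(u)=\phi u$ for all $u\in\VV$.
\end{lemma}

\begin{proof}
Let $f\in\mathcal C$ represent $\psi(y^h)$. By Schur's lemma, $P_f=cy^h$ for some $c\in E$. Since $d/dz$ kills $y^h$, the derivative $f'(z)$ is a polynomial on $F$. For large $|z|$ we have
\[f(z)=z^hf(1,z^{-1})+c\lambda(z).\]
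Hence near $\infty$ the function $f'$ is a Laurent series of degree at most $h-1$ in which $z^{-1}$ has coefficient $c$. It follows that $c=0$ and $\deg f'\leqslant h-1$. After subtracting an element of $V$ from $f$ we have $f'=0$. Then $f(z)$ is locally constant on $F$ and constant near $\infty$, so $f=\phi y^h$ with $\phi$ locally constant on $\PP^1(F)$. The claim follows because $y^h$ generates $V$ under the Lie algebra.
\end{proof}

\begin{lemma}\label{socle}
Every non-zero closed $G$-stable subspace $M$ of $\Sigma$ contains $\Sigma^0$.
\end{lemma}

\begin{proof}
The operator $(d/dz)^{h+1}$ identifies $\Sigma^1/\Sigma^0$ with a locally $F$-analytic principal series of weight $-h-2$. The corresponding Verma module is simple, so this principal series is topologically irreducible by the main theorem of~\cite{OS10}. Moreover $\Sigma^1$ is admissible. By~\cite[proposition~6.4]{ST03}, closed subrepresentations of admissible locally analytic representations are admissible, and morphisms between admissible representations have closed image.

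Suppose that $M$ does not contain $\Sigma^0$, so that $M\cap\Sigma^0=0$. If $M\cap\Sigma^1\neq0$, then $M\cap\Sigma^1$ surjects onto $\Sigma^1/\Sigma^0$ by the facts above. Choose $f\in M$ congruent to $z^{h+1}\one_\OO$ modulo $\Sigma^0$. Its derivative lies in $M\cap\Sigma^0=0$, so $f'$ is a polynomial on all of $F$. This contradicts $f^{(h+1)}=(h+1)!\,\one_\OO$. Therefore $M\cap\Sigma^1=0$ and $M\cong V$, which contradicts lemma~\ref{lalg}.
\end{proof}

\section{Schottky groups and admissible representations}\label{secSch}

Let $G$ act on $\PP^1(F)$ by $g[\xi]=[\xi g^{-1}]$. An oriented edge $e$ of the Bruhat--Tits tree has a source $s(e)$, a target $t(e)$, and an opposite $\bar e$. The ends through $e$ form a ball $U_e\subset\PP^1(F)$, whose complement is $U_{\bar e}$. The \emph{successors} of $e$ are the $q$ edges $e'\neq\bar e$ with $s(e')=t(e)$, and their balls partition $U_e$. We let $e_0$ be the edge with $U_{e_0}=\{[z:1]\mid z\in\OO\}$, and we put $v_0=s(e_0)$.

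Let $\cF$ be a finite subtree such that the number of edges leaving $\cF$ is even. For example, $\cF$ can be a single edge. Label the edges leaving $\cF$ as $e_{\pm1},\dots,e_{\pm m}$, and choose $\gamma_1,\dots,\gamma_m\in G$ with
\begin{equation}\label{pairing}
\gamma_i\bar e_{-i}=e_i.
\end{equation}
By the ping-pong argument, the $\gamma_i$ freely generate a subgroup $\Gamma$ of $G$. It acts on the tree freely and without inversions, and the vertices of $\cF$ represent the orbits of vertices (see~\cite[I.3]{Ser80}). We call such a $\Gamma$ a \emph{cocompact Schottky group}.

By a \emph{unitary $\Gamma$-module} we mean a finite-dimensional representation of $\Gamma$ over $E$ with a stable lattice. We derive theorem~\ref{main} from the following statement.

\begin{theorem}\label{main2}
There are a cocompact Schottky group $\Gamma$, a unitary $\Gamma$-module $W$, and a continuous $\Gamma$-equivariant linear map $\mu:\Sigma\to W$ with $\mu(\Sigma^0)\neq0$. If $h'<h+2$, then $\Gamma$ can be any cocompact Schottky group.
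\end{theorem}

Indeed, let $\Pi$ be the space of continuous functions $\Phi:G/\varpi^\ZZ\to W$ such that $\Phi(\gamma g)=\gamma\Phi(g)$ for $\gamma\in\Gamma$. With the supremum norm and the action by right translation, $\Pi$ is a unitary Banach representation of $G$. Its restriction to $\GL_2(\OO)$ is a finite direct sum of copies of the space of continuous functions on $\GL_2(\OO)$, so it is admissible. The map
\[\Sigma\longrightarrow\Pi,\qquad f\longmapsto\bigl(g\mapsto\mu(gf)\bigr)\]
is equivariant. It is continuous because $\Gamma\backslash G/\varpi^\ZZ$ is compact and compact subsets of $G$ act equicontinuously on $\Sigma$. Its kernel does not contain $\Sigma^0$, so it is injective by lemma~\ref{socle}.

The use of cocompact groups to produce invariant norms goes back to~\cite{Tei93} and~\cite{Bre04}. What allows us to reach every $\LL$ is that $\Gamma$ is free, so that $W$ can be varied at will. The rest of the article proves theorem~\ref{main2}.

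\section{Notation}\label{secNot}

Let $e=ge_0$. We say that $f\in\mathcal C$ is \emph{analytic on $U_e$} if the restriction of $(g^{-1}f)(z)$ to $\OO$ lies in the Tate algebra $E\langle z\rangle$. This does not depend on $g$. Indeed, up to scalars the stabilizer of $e_0$ consists of the $\mat abcd\in\GL_2(\OO)$ with $\varpi\mid b$, and for these the function $\lambda(bz+d)$ lies in $E\langle z\rangle$. A function that is analytic on a ball is analytic on every smaller ball. The notion passes to $\Sigma$.

For a finite non-empty subtree $\cS$, let $\Sigma_\cS$ be the space of elements of $\Sigma$ that are analytic on $U_e$ for every $e$ leaving $\cS$. It is a Banach space, and $\Sigma=\varinjlim\Sigma_\cS$ topologically. For a vertex $v$ and an edge $e$ we put
\[X_v=\Sigma_{\{v\}},\qquad Y_e=Y_{\bar e}=\{f\in\Sigma\mid f\text{ is analytic on }U_e\text{ and on }U_{\bar e}\}.\]
Then $Y_e\subset X_{s(e)}\cap X_{t(e)}$. The functions $P\ell_\lambda$ show that $Y_{e_0}$, and hence every $Y_e$, surjects onto $\Sigma/\Sigma^1$. Stabilizers of vertices and of unoriented edges are compact modulo $\varpi^\ZZ$. We can therefore fix norms on all $X_v$ and $Y_e$ so that $G$ permutes these spaces isometrically.

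Let $Q_e\subset\Sigma^1/\Sigma^0$ be the image of the functions that are analytic on $U_e$ and zero on $U_{\bar e}$. Thus
\[Q_{e_0}=\bigl(E\langle z\rangle/E[z]_{\leqslant h}\bigr)\otimes H.\]
We give this space the Gauss norm, which the stabilizer of $e_0$ preserves, and we transport the norm to every $Q_e$. If $e'$ is a successor of $e$, then restriction of functions defines a map $Q_e\to Q_{e'}$. In suitable coordinates it is
\[f(z)\otimes w\longmapsto\varpi^{-h/2}f(a+\varpi z)\otimes\mat\varpi0a1w\]
with $a\in\OO$. If $f$ has integral coefficients, then the coefficient of $z^j$ in $f(a+\varpi z)$ is divisible by $\varpi^j$, and only the coefficients with $j>h$ matter. Hence
\begin{equation}\label{estimate}
Q_e\to Q_{e'}\text{ is compact, of norm at most }|\varpi|^{(h+2-h')/2}.
\end{equation}

\section{Variation of the group $\Gamma$}\label{secVar}

Let us call $\Gamma$ \emph{good} if zero is the only continuous $\Gamma$-invariant linear form on $\Sigma/\Sigma^0$. The first assertion below is the familiar estimate of Amice--V\'elu and Vishik. The second is needed only for the other weights.

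\begin{lemma}\label{good}
If $h'<h+2$, then every cocompact Schottky group is good. In all cases there is a good cocompact Schottky group.
\end{lemma}

\begin{proof}
Let $\mu$ be a continuous $\Gamma$-invariant linear form on $\Sigma/\Sigma^0$. Suppose first that it vanishes on $\Sigma^1$. Then $u\mapsto\sup_{g\in G}|\mu(gu)|$ is a finite $G$-invariant seminorm on the irreducible representation $\VV$. It is not a norm, because $\mat\varpi001$ has an eigenvalue of absolute value $|\varpi|^{(h+h')/2}<1$. So $\mu=0$. It therefore suffices to show that $\mu$ vanishes on every $Q_e$.

Define an operator $T_\Gamma$ on $Q_\cF=\bigoplus_{s(e)\in\cF}Q_e$ as follows. If $e$ lies in $\cF$, then $T_\Gamma$ sends an element of $Q_e$ to its restrictions to the successors of $e$. If $e=e_{\pm i}$, then $T_\Gamma$ first applies $\gamma_i^{\mp1}$, which carries $e$ to the edge $\bar e_{\mp i}$ entering $\cF$, and then restricts to the successors of that edge. By~\eqref{estimate}, $T_\Gamma$ is compact. Additivity and invariance give $\mu\circ T_\Gamma=\mu$ on $Q_\cF$. Since the edges with source in $\cF$ represent all orbits, $\Gamma$ is good as soon as $1-T_\Gamma$ is invertible. If $h'<h+2$, this holds because $\|T_\Gamma\|<1$.

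In general, start with any generators $\gamma_i^\circ$ and consider
\[\gamma_i=\gamma_i^\circ(1+\varpi^nx_i),\qquad x=(x_i)\in M_2(\OO)^m.\]
For large $n$ these still satisfy~\eqref{pairing}. Also for large $n$, the element $1+\varpi^nx_i$ acts on the functions on each of the finitely many relevant balls by a substitution
\[f(z)\longmapsto(bz+d)^hf\Bigl(\frac{az+c}{bz+d}\Bigr),\]
where $a-1$, $b$, $c$, $d-1$ are linear forms in $x$ with coefficients in $\varpi\OO$. This substitution is an automorphism of $E\langle x\rangle\langle z\rangle$ that preserves the polynomials of degree at most $h$ in $z$.

Now introduce independent variables $\beta_{i,\tau}\in\GL_2$, for $\tau\neq\mathrm{id}$. Let $T(x,\beta)$ be defined like $T_\Gamma$, except that $\gamma_i$ acts on the factor $H$ as $\bigotimes_\tau\Sym^{k_\tau-2}(\beta_{i,\tau})$. This is an analytic family of compact operators over the product of the closed unit polydisc and a power of $\GL_2^{\mathrm{an}}$. The Fredholm determinant
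\[\Delta(x,\beta)=\det\bigl(1-T(x,\beta)\bigr)\]
is a rigid analytic function on this smooth connected space, and it is non-zero at a point exactly when $1-T(x,\beta)$ is invertible there (see~\cite{Ser62} and~\cite[part~A]{Col97}). The operator $T(0,1)$ is a direct sum of copies of the operator for trivial $H$, so it has norm less than one. Hence $\Delta\neq0$.

It follows that $\Delta$ restricts to a non-zero power series on the polydisc
\[\beta_{i,\tau}=\tau(\varpi)^{-\val(\det\gamma_i^\circ)/2}\,\tau(\gamma_i^\circ)\bigl(1+\tau(\varpi)^nx_{i,\tau}\bigr),\qquad\|x_i\|,\|x_{i,\tau}\|\leqslant1.\]
The operators $T_\Gamma$ correspond to the points with $x_i\in M_2(\OO)$ and $x_{i,\tau}=\tau(x_i)$. Write the entries of the $x_i$ in a $\ZZ_p$-basis of $\OO$. Since the embeddings are linearly independent, this is an invertible linear change of the variables $(x_i,x_{i,\tau})$. It gives a non-zero convergent power series on $\ZZ_p^{4m[F:\QQ_p]}$, and any point where that series does not vanish gives a good group.
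\end{proof}

From now on $\Gamma$ is a good cocompact Schottky group.

\section{Table of assumptions and definitions}\label{secList}

The table lists the notation fixed so far. Its last three rows are new.

\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{r|l}
$F,\OO,\varpi,q$ & the base field, its integers, a uniformizer, and $\#\OO/\varpi$.\\
$h,h'$ & $h=k-2$ and $h'=\sum_{\tau\neq\mathrm{id}}(k_\tau-2)$, with $h+h'>0$.\\
$\VV$ & the irreducible representation $V\otimes H$.\\
$\Sigma^0\subset\Sigma^1\subset\Sigma$ & $\Sigma=\Sigma(k,\LL)\otimes H$, with $\Sigma^0=\St\otimes\VV$ and $\Sigma/\Sigma^1=\VV$.\\
$X_v$ & the elements of $\Sigma$ analytic on the $q+1$ balls at $v$.\\
$Y_e$ & the elements of $\Sigma$ analytic on $U_e$ and on $U_{\bar e}$.\\
$Q_e$ & the image in $\Sigma^1/\Sigma^0$ of the analytic functions on $U_e$.\\
$\Gamma$ & a good cocompact Schottky group, free on $\gamma_1,\dots,\gamma_m$.\\
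$\OO_E,\pi,\kappa$ & the integers, a uniformizer, and the residue field of $E$.\\
$R$ & the $p$-adic completion of $\OO_E[\Gamma]$, so that $R/\pi R=\kappa[\Gamma]$.\\
$\RR$ & the Banach algebra $R[1/p]$.
\end{tabular}
\end{center}

\section{Matrices over free group algebras}\label{secFree}

The three lemmas in this section use nothing about $\Gamma$ except that it is free of finite rank.

A matrix $A\in M_N(\RR)$ acts on row vectors by $x\mapsto xA$, and we write $C_A=\RR^N/\RR^NA$. A unitary $\Gamma$-module $(W,\rho)$ is an $\RR$-module by continuity, and
\begin{equation}\label{hom}
\Hom_\RR(C_A,W)=\ker\bigl(\rho(A):W^N\to W^N\bigr).
\end{equation}
We call two square matrices \emph{equivalent} if, after adding identity blocks, they differ by left and right multiplication by invertible matrices over $\RR$. Equivalent matrices have isomorphic kernels and isomorphic cokernels. We call a square matrix $\bar A$ over $\kappa[\Gamma]$ \emph{non-degenerate} if $\det\bar\rho(\bar A)\neq0$ for some $n\geqslant1$ and some $\bar\rho:\Gamma\to\GL_n(\Fpbar)$.

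We use the following theorem, which holds in every characteristic. It comes from the work of Cohn~\cite{Coh95} and from the description of semi-invariants of quivers in~\cite{DW00} and~\cite{DZ01}. For this formulation see~\cite[sections~1.2 and~1.3]{IQS17}.

\begin{theorem}\label{shrunk}
Let $A_0,\dots,A_m\in M_N(\Fpbar)$. Suppose that $\det(\sum_iA_i\otimes Z_i)=0$ for all $n\geqslant1$ and all $Z_0,\dots,Z_m\in M_n(\Fpbar)$. Then there is a subspace $S\subset\Fpbar^N$ such that $\dim\sum_iA_iS<\dim S$.
\end{theorem}

\textbf{Finding a non-degenerate reduction.} The rescaling step in the next proof is the one used by Hirai~\cite{Hir19} and Oki~\cite{Oki19} to compute valuations of Dieudonn\'e determinants. It is also analogous to Langton's elementary modifications of vector bundles.

\begin{lemma}\label{reduce}
Let $A\in M_N(\RR)$, and suppose that $\det\rho_0(A)\neq0$ for some non-zero unitary $\Gamma$-module $\rho_0$. After a finite unramified extension of $E$, the matrix $A$ is equivalent to a matrix over $R$ whose reduction is non-degenerate.
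\end{lemma}

\begin{proof}
After scaling we may assume that $A$ has entries in $R$. Put
\[\nu(A)=\frac{\val_\pi(\det\rho_0(A))}{\dim\rho_0}\in[0,\infty).\]
Suppose that $\bar A$ is degenerate. We construct, over an unramified extension, an equivalent matrix over $R$ for which $\nu$ is smaller by at least one. Since $\nu$ is non-negative, this can be done only finitely many times, and the lemma follows.

We first make $\bar A$ linear, by Higman's trick~\cite{Hig40}. For a column $b$, a row $c$, and an element $u\in\Gamma$ we have
\[\begin{pmatrix}1&bu^{-1}\\0&1\end{pmatrix}\begin{pmatrix}A&0\\0&u\end{pmatrix}\begin{pmatrix}1&0\\-u^{-1}c&1\end{pmatrix}=\begin{pmatrix}A-bu^{-1}c&b\\-c&u\end{pmatrix}.\]
If $b$ and $c$ have entries in $R$, then the matrix on the right is equivalent to $A$, has the same $\nu$, and has degenerate reduction. We take $b$ and $c$ with one non-zero entry each. With $u=1$ we can replace a word of length at least two in an entry of $\bar A$ by two shorter words. With $u=\gamma_i$ and constant $b,c$ we can remove an occurrence of $\gamma_i^{-1}$. After finitely many steps, and with a larger $N$, we have
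\[\textstyle\bar A=A_0+\sum_{i=1}^mA_i\gamma_i,\qquad A_i\in M_N(\kappa).\]

Applying degeneracy to the representation $\gamma_i\mapsto Z_iZ_0^{-1}$, we find that $\det(\sum_iA_i\otimes Z_i)=0$ for all invertible $Z_i$. By Zariski density the same holds for all $Z_i$. Theorem~\ref{shrunk} gives a subspace $S$, which is defined over $\kappa$ after an unramified extension of $E$. Put $s=\dim S$ and $r=N-\dim\sum_iA_iS$, so that $r+s>N$. After multiplying on both sides by elements of $\GL_N(\OO_E)$ we have
\[A=\begin{pmatrix}\pi A_{11}&A_{12}\\A_{21}&A_{22}\end{pmatrix},\]
where all $A_{ij}$ have entries in $R$ and $A_{11}$ has size $r\times s$. Divide the first $r$ rows by $\pi$ and multiply the last $N-s$ columns by $\pi$. The result is the equivalent matrix
\[\begin{pmatrix}A_{11}&A_{12}\\A_{21}&\pi A_{22}\end{pmatrix}\]
over $R$, and $\nu$ has decreased by $r+s-N\geqslant1$.
\end{proof}

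\begin{lemma}\label{inj}
If $\bar A\in M_N(\kappa[\Gamma])$ is non-degenerate, then $x\mapsto x\bar A$ is injective on $\kappa[\Gamma]^N$.
\end{lemma}

\begin{proof}
Let $x\neq0$. Since $\Gamma$ is residually finite, $\bar\rho(x)\neq0$ for the regular representation $\bar\rho$ of some finite quotient. By taking multiples of representations, we find an $n$ for which both conditions $\bar\rho(x)\neq0$ and $\det\bar\rho(\bar A)\neq0$ define non-empty open subsets of the irreducible variety $\Hom(\Gamma,\GL_n)=\GL_n^m$. At a point of their intersection we have $\bar\rho(x\bar A)\neq0$.
\end{proof}

\textbf{Free submodules of finite codimension.} The last lemma is a form of a theorem of Lewin~\cite{Lew69}. We include a proof.

\begin{lemma}\label{lewin}
Let $M$ be a finitely presented $\kappa[\Gamma]$-module and let $0\neq b\in M$. There is a submodule $L\subset M$ that is free of finite rank, has finite codimension, and does not contain $b$.
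\end{lemma}

\begin{proof}
Choose a finite presentation with generators $x_j$. Choose $r$ so that the relations, and an expression for $b$, involve only words of length at most $r$. Let $D\subset M$ be the $\kappa$-span of the $wx_j$ with $w$ of length at most $r$, and let $D_i=D\cap\gamma_i^{-1}D$. Let $M'$ be the quotient of $\kappa[\Gamma]\otimes_\kappa D$ by the submodule generated by the elements
\[\gamma_i\otimes d-1\otimes\gamma_id,\qquad d\in D_i.\]
By induction on the length, $w\otimes x_j=1\otimes wx_j$ in $M'$ for all $w$ of length at most $r$. Hence $x_j\mapsto1\otimes x_j$ defines a surjection $M\to M'$. Its composite with the natural map $M'\to M$ is the identity, so $M'=M$.

Extend each injection $\gamma_i:D_i\to D$ to an automorphism $a_i$ of $D$. Since $\Gamma$ is free, $\gamma_i\mapsto a_i$ makes $D$ into a $\Gamma$-module $D^a$. The augmented chain complex of the Cayley tree, tensored with $D^a$, is isomorphic to an exact sequence
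\[\textstyle0\longrightarrow\bigoplus_{i=1}^m\kappa[\Gamma]\otimes D\longrightarrow\kappa[\Gamma]\otimes D\longrightarrow D^a\longrightarrow0,\]
in which the first map sends $1\otimes d$ in the $i$th summand to $\gamma_i\otimes d-1\otimes a_id$. The module $M'$ is the quotient of the middle term by the image of $\bigoplus_i\kappa[\Gamma]\otimes D_i$. So we obtain a surjection $M\to D^a$ whose kernel $L$ is isomorphic to $\bigoplus_i\kappa[\Gamma]\otimes(D/D_i)$. This surjection is the identity on $D$, and $b\in D$.
\end{proof}

\section{Computing the completion of $\Sigma$}\label{secComp}

In this section we present the completion of $\Sigma$ as an $\RR$-module, in three lemmas. The complex that we use is a locally analytic version of the resolutions of Schneider and Stuhler~\cite{SS97}. For principal series, such versions were studied by Lahiri~\cite{Lah20}.

Let $X=\bigoplus_vX_v$. Let $Y$ be the space of finitely supported families $(y_e)$, indexed by the oriented edges, with $y_e\in Y_e$ and $y_{\bar e}=-y_e$. Define
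\[\textstyle\partial:Y\to X,\qquad(\partial y)_v=\sum_{s(e)=v}y_e.\]
Let $\widehat X$ and $\widehat Y$ be the completions for the supremum norms. They consist of the families that tend to zero. They are unitary representations of $G$, hence $\RR$-modules, and $\partial$ extends continuously to them.

\begin{lemma}\label{exact}
Summation of the components identifies $X/\partial Y$ with $\Sigma$. A linear map from $\Sigma$ to a Banach space is continuous if it is continuous on each $X_v$.
\end{lemma}

\begin{proof}
We show by induction on the finite subtree $\cS$ that $\bigoplus_{v\in\cS}X_v\to\Sigma_\cS$ is surjective, and that its kernel consists of the boundaries of the families supported on $\cS$. Both claims of the lemma follow, the second by the open mapping theorem.

The statement is clear for a single vertex. Let $\cS'$ be obtained from $\cS$ by adding an edge $e$ that leaves $\cS$ and the vertex $v=t(e)$. It suffices to show that
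\[\Sigma_\cS\cap X_v=Y_e\qquad\text{and}\qquad\Sigma_\cS+X_v=\Sigma_{\cS'}.\]
The first equality holds because elements of $\Sigma_\cS$ are analytic on $U_e$ and elements of $X_v$ are analytic on $U_{\bar e}$. For the second, let $f\in\Sigma_{\cS'}$. After subtracting an element of $Y_e$ we may assume that $f\in\Sigma^1$. A representative of $f$ is then homogeneous, and it is the sum of $f\one_{U_{\bar e}}\in\Sigma_\cS$ and $f\one_{U_e}\in X_v$.
\end{proof}

We put $C=\widehat X/\partial\widehat Y$, and we write $\iota:\Sigma\to C$ for the equivariant map given by lemma~\ref{exact}. The same lemma shows that the Hausdorff quotient of $C$ is the universal unitary completion of $\Sigma$.

\begin{lemma}\label{square}
There are a square matrix $A\in M_N(\RR)$, a Banach $\RR$-module $Z$, and topological $\RR$-linear isomorphisms $\widehat Y\cong\RR^N\oplus Z$ and $\widehat X\cong\RR^N\oplus Z$ that identify $\partial$ with $A\oplus\mathrm{id}_Z$.
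\end{lemma}

\begin{proof}
The filtration $\Sigma^0\subset\Sigma^1\subset\Sigma$ induces filtrations of $Y_e$ and $X_v$, with graded pieces
\[\textstyle\VV,\quad Q_e\oplus Q_{\bar e},\quad\VV\qquad\text{and}\qquad\VV^{q+1}/\VV,\quad\bigoplus_{s(e)=v}Q_e,\quad\VV,\]
respectively. Split them continuously at representatives of the $\Gamma$-orbits, and transport the splittings by $\Gamma$. Suppose that there are $n_0$ orbits of vertices and $n_1$ orbits of unoriented edges. Let $\widehat Q$ be the completed direct sum of the $Q_e$ over all oriented edges. Since $\Gamma$ acts freely, we obtain
\[\widehat Y\cong\RR^{2n_1\dim\VV}\oplus\widehat Q,\qquad\widehat X\cong\RR^{(q+1)n_0\dim\VV}\oplus\widehat Q.\]
The two finite ranks are equal, because $2n_1=(q+1)n_0$.

As $\partial$ respects the filtrations, its $(\widehat Q,\widehat Q)$-block is the map induced on the middle graded pieces. Let $y\in\widehat Y$ have all its components in $\Sigma^1$, and let $b_e\in Q_e$ be the class of the restriction of $y_e$ to $U_e$. The restriction of $y_e$ to $U_{\bar e}$ has class $-b_{\bar e}$. Therefore the restriction of $(\partial y)_{s(e')}$ to $U_{e'}$ has class
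\[\textstyle b_{e'}-\sum_eb_e|_{U_{e'}},\]
where $e$ runs over the edges that have $e'$ as a successor. So the block is $1-T$, where $T$ is built from the restriction maps in~\eqref{estimate}.

For each $e$ in a set of orbit representatives, identify $Q_e$ with $Q_{e_0}$ by an element of $G$. Decompose it into the finite-dimensional span of the terms of degree less than $J$ in $z$ and the closed span of the terms of degree at least $J$. Transporting this decomposition by $\Gamma$, we write $\widehat Q$ as the direct sum of a free $\RR$-module of finite rank and a module $Z$. The restriction maps are compact, and there are finitely many of them modulo $\Gamma$. Hence for large $J$ the composite of $T$ with the projection to $Z$ has norm less than one.

We now have $\widehat Y\cong\RR^N\oplus Z\cong\widehat X$ with the same $N$ on both sides, and the $(Z,Z)$-block of $\partial$ is invertible. Row and column operations with this block bring $\partial$ to the form $A\oplus\mathrm{id}_Z$.
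\end{proof}

\begin{lemma}\label{survive}
If $\partial$ is injective on $\widehat Y$, then $\iota(\Sigma^0)\neq0$.
\end{lemma}

\begin{proof}
Suppose that $\iota(\Sigma^0)=0$. For $u\in\VV$, the element $\one_{U_{e_0}}u\in X_{v_0}\subset\widehat X$ is then equal to $\partial y(u)$ for a unique $y(u)\in\widehat Y$. By uniqueness, $u\mapsto y(u)$ is linear and commutes with the stabilizer of $e_0$. So each component $u\mapsto y(u)_e$ commutes with an open subgroup of $G$. By lemma~\ref{lalg} it is multiplication by some $\phi_e\in\St$. Since it takes values in $Y_e$, the function $\phi_e$ is constant on $U_e$ and on $U_{\bar e}$. Thus
\[y(u)_e=c_e\one_{U_e}u\]
for scalars $c_e$. We have $c_{\bar e}=c_e$, because $\one_{U_{\bar e}}=-\one_{U_e}$ in $\St$.

At a vertex $v\neq v_0$, the equation $\sum_{s(e)=v}c_e\one_{U_e}=0$ in $\St$ says that the $c_e$ with $s(e)=v$ are all equal. Hence $c_e$ is constant on each of the $q+1$ branches of the tree at $v_0$. The equation at $v_0$ shows that one of these constants is non-zero. Let $e=g_ee_0$ go to infinity in that branch. Since $y(u)\in\widehat Y$, we get
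\[\|\one_{U_{e_0}}g_e^{-1}u\|_{Y_{e_0}}=\|\one_{U_e}u\|_{Y_e}\longrightarrow0\]
for every $u$. So $g_e^{-1}$ tends to zero in $\End(\VV)$. This is impossible, because its determinant is a unit.
\end{proof}

\section{Proof of theorem~\ref{main}}\label{secProof}

We saw in section~\ref{secSch} that it is enough to prove theorem~\ref{main2}. We deduce that theorem from the following proposition, which holds for every free group of finite rank.

\begin{proposition}\label{mainprop}
Let $A\in M_N(\RR)$, and suppose that $\det\rho_0(A)\neq0$ for some non-zero unitary $\Gamma$-module $\rho_0$. Then:
\begin{enumerate}
\item the map $x\mapsto xA$ is injective on $\RR^N$;
\item for every non-zero $b\in C_A$ there are a unitary $\Gamma$-module $W$ and an $\RR$-linear map $C_A\to W$ that does not kill $b$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof that proposition~\ref{mainprop} implies theorem~\ref{main2}]
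By lemma~\ref{good}, it suffices to find $W$ and $\mu$ for a good group $\Gamma$. Let $A$ be the matrix from lemma~\ref{square}, so that $C\cong C_A$. Let $\alpha:C\to W$ be an $\RR$-linear map to a unitary $\Gamma$-module. It is continuous on $\RR^N$, and hence on $\widehat X$. So $\alpha\circ\iota$ is a continuous $\Gamma$-equivariant map on $\Sigma$, by lemma~\ref{exact}. Moreover $\alpha\circ\iota\neq0$ if $\alpha\neq0$, because $X$ is dense in $\widehat X$. Let $\rho_0$ be the trivial one-dimensional module. There are two cases.
\begin{itemize}
\item \emph{Suppose that $\det\rho_0(A)=0$.} By~\eqref{hom} there is a non-zero $\alpha:C\to E$. Then $\mu=\alpha\circ\iota$ is a non-zero continuous invariant linear form on $\Sigma$. Since $\Gamma$ is good, $\mu(\Sigma^0)\neq0$.
\item \emph{Suppose that $\det\rho_0(A)\neq0$.} By part~(1) of the proposition, $\partial$ is injective on $\widehat Y$. By lemma~\ref{survive} there is some $f\in\Sigma^0$ with $\iota(f)\neq0$. Part~(2) gives a map $\alpha:C\to W$ with $\alpha(\iota(f))\neq0$, and we take $\mu=\alpha\circ\iota$.\qedhere
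\end{itemize}
\end{proof}

\section{Proof of proposition~\ref{mainprop}}\label{secProof2}

Both conclusions depend only on the equivalence class of $A$. They can also be checked after a finite extension $E'$ of $E$, since a unitary $\Gamma$-module over $E'$ is one over $E$ by restriction of scalars. By lemma~\ref{reduce} we may therefore assume that $A\in M_N(R)$ and that $\bar A$ is non-degenerate.

By lemma~\ref{inj}, the map $x\mapsto xA$ on $R^N$ is injective modulo $\pi$. It is thus an isometry, which proves~(1). In particular its image is closed and saturated. So
\[C^\circ=R^N/R^NA\]
is $\pi$-torsion-free, $\pi$-adically separated, and complete, and $C_A=C^\circ[1/p]$.

To prove~(2), scale $b$ so that $b\in C^\circ\setminus\pi C^\circ$. The $\kappa[\Gamma]$-module $M=C^\circ/\pi C^\circ$ is finitely presented. By lemma~\ref{lewin} it has a free submodule $L$, of finite rank $n$ and of finite codimension, that does not contain the image of $b$. Lifting a basis of $L$ to $C^\circ$, we get an $R$-linear map
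\[\theta:R^n\longrightarrow C^\circ\]
that is injective modulo $\pi$. As before, its image is closed and saturated. Hence $W^\circ=C^\circ/\theta(R^n)$ is $\pi$-torsion-free, separated, and complete, and
\[W^\circ/\pi W^\circ=M/L\]
is finite-dimensional. It follows that $W^\circ$ is a free $\OO_E$-module of finite rank, so $W=W^\circ[1/p]$ is a unitary $\Gamma$-module. The image of $b$ in $W^\circ$ is non-zero, since it is non-zero in $M/L$. This proves proposition~\ref{mainprop}, and with it theorems~\ref{main2} and~\ref{main}.\qed

\section{Final remarks}\label{secFinal}

We record two by-products. The first is a $p$-adic Wiener lemma for free groups. Related statements for polynomial matrices over free algebras can be found in~\cite{HKV19}.

\begin{corollary}
A square matrix over $\RR$ is invertible if and only if its image in every unitary $\Gamma$-module is invertible.
\end{corollary}

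\begin{proof}
One implication is clear. If every $\rho(A)$ is invertible, then by~\eqref{hom} the module $C_A$ has no non-zero map to a unitary $\Gamma$-module. Proposition~\ref{mainprop} then shows that $x\mapsto xA$ is bijective.
\end{proof}

The second concerns the Mumford curve uniformized by $\Gamma$. Let $H$ be trivial and let $k>2$. A continuous $\Gamma$-equivariant map $\mu:\Sigma^1\to W$ is the boundary distribution of a $W$-valued rigid analytic modular form of weight $k$. For a locally $F$-analytic homomorphism $\chi:F^\times\to E$, define $\ell_\chi$ as in section~\ref{secRep}. Let $c_\chi(\mu)\in H^1(\Gamma,\Hom(V,W))$ be the class of the cocycle
\[\gamma\longmapsto\Bigl(P\mapsto\mu\bigl(P(\xi)\,(\ell_\chi(\xi\gamma)-\ell_\chi(\xi))\bigr)\Bigr).\]
Up to normalization, $c_{\log_0}$ and $c_{v_p}$ are the two period maps that Teitelbaum compares in~\cite{Tei90} to define his $\LL$-invariant. Here $v_p$ is the valuation with $v_p(p)=1$.

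\begin{corollary}
For every cocompact Schottky group $\Gamma$, every $k>2$, and every $\LL\in E$, there are a unitary $\Gamma$-module $W$ and a non-zero continuous $\Gamma$-equivariant map $\mu:\Sigma^1\to W$ such that
\[c_{\log_0}(\mu)+\LL\,c_{v_p}(\mu)=0.\]
\end{corollary}

\begin{proof}
Since $h'=0$, theorem~\ref{main2} applies to $\Gamma$ and gives a map $\mu:\Sigma\to W$ that is non-zero on $\Sigma^1$. The cocycle for $\lambda=\log_0+\LL v_p$ is the coboundary of $P\mapsto\mu(P\ell_\lambda)$, and $c_\chi$ is linear in $\chi$.
\end{proof}

Finally, we point out the limits of the argument. It produces an admissible representation that receives a non-zero map from $B(k,\LL)$. It does not decide whether $B(k,\LL)$ is itself admissible or irreducible, or whether it determines $\LL$. It also needs the matrix in lemma~\ref{square} to be square. Each further $\LL$-invariant adds a copy of $\VV$ at every vertex and every edge, and hence more relations than generators. This is why we prescribe the $\LL$-invariant at only one embedding.

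\end{document}
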